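\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\vep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\F}{\mathsf F}
\newcommand{\G}{\mathsf G}
\newcommand{\Nn}{\mathsf N}
\newcommand{\Tk}{\mathsf T}
\newcommand{\Cm}{\mathsf C}
\newcommand{\uu}{\mathsf u}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\He}{H_{\mathrm{el}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

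\begin{document}

\title{From Electrons and Nuclei to Ideal Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the compressible Euler--Poisson equations of a cold star, with the Fermi pressure law and a free vacuum boundary, from a neutral quantum system of point nuclei and electrons with Coulomb and Newton interactions. The nuclei obey the Schr\"odinger equation on the exact many-electron ground state energy surface (Born--Oppenheimer dynamics). The error is bounded by a power of the Wigner--Seitz radius, uniformly in the number of particles, so the thermodynamic limit may be taken before the density is made large. We assume neither ergodicity of the nuclear motion nor a spectral gap. The proof uses a quantum modulated energy. Its new ingredient is an estimate showing that the kinetic stress of the electronic ground state is nearly isotropic, up to an error linear in the modulated energy, for every configuration of the nuclei. We also obtain the same fluid equations from the full Schr\"odinger equation of electrons and nuclei, by first letting the mass ratio tend to zero after an arbitrarily small generic perturbation that removes level crossings.
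\end{abstract}
\maketitle

\section{Introduction}
The \emph{Euler--Poisson system}
\begin{equation}\label{eq:EP}
\begin{cases}
\p_t n+\dv(nu)=0\\
n(\p_t u+u\cdot\nabla u)+\nabla P=g\,n\,\nabla V*n\\
P=\frac15(3\pi^2)^{2/3}n^{5/3},
\end{cases}
\qquad x\in\R^3,\quad V(x)=\frac1{4\pi|x|},
\end{equation}
governs cold, dense matter with density $n$ and velocity $u$. For $g=0$ it is the isentropic Euler system. For $g>0$ it is the dynamical form of Fowler's model of a white dwarf \cite{Fow}. The nuclei carry the mass of this fluid, and the exclusion principle for the electrons supplies its pressure. The Coulomb force, which is absent from \eqref{eq:EP}, makes the two species move together. Our aim is to recover \eqref{eq:EP} from the quantum mechanics of these particles.

\subsection{Background}
At fixed density and interaction, Olla, Varadhan and Yau \cite{OVY} derived the Euler equations from classical particles with an added noise. Nachtergaele and Yau \cite{NY} derived them from fermions with short-range forces, assuming an ergodicity property and certain a priori bounds on the evolution.

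Unconditional results are available for cold systems, through the modulated energy method of Brenier \cite{Bre} and Serfaty \cite{Ser}. Golse and Paul \cite{GP} obtained the pressureless Euler--Poisson system from the $N$-body Schr\"odinger equation with Coulomb repulsion. Rosenzweig \cite{Ros}, building on the classical results \cite{HI,Ros2}, obtained the incompressible Euler equation from a Coulomb gas in a rigid neutralizing background. His coupling constant is $1/(\vep^2N)$, and in three dimensions he requires $\vep^{-2}N^{-2/3}\to0$. Confinement and magnetic fields are treated in \cite{RS,BP}, and \cite{Ros3} surveys the subject. Compressible Euler equations have been derived for bosons with rescaled repulsive potentials \cite{CSWZ,CSZ}. In all of this work there is one species, the forces are repulsive, and there is no Fermi pressure.

In real matter the neutralizing background is a Fermi gas, it attracts the nuclei, and its kinetic energy is the source of the pressure. The statics of such systems is well understood. Lieb and Simon \cite{LSi} justified Thomas--Fermi theory, and Lieb and Yau \cite{LY1} derived the equilibrium theory of cold stars from gravitating fermions. On the dynamical side, Han-Kwan \cite{HK} obtained compressible Euler equations from a Vlasov equation for ions in which the electron response is prescribed. We know of no earlier derivation of fluid dynamics from a many-body system of electrons and nuclei.

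\subsection{Informal statement of results}
We consider $N$ nuclei of charge $Z$ at $X=(x_1,\dots,x_N)$ and $N_e=ZN$ electrons of spin $\frac12$ at $Y=(y_1,\dots,y_{N_e})$. Write $\mu_X=\frac1N\sum_i\delta_{x_i}$, $\mu_Y=\frac1{N_e}\sum_j\delta_{y_j}$, and
\[
\F[\nu]=\frac12\iint_{x\ne y}V(x-y)\,d\nu(x)\,d\nu(y).
\]
In macroscopic units, the electronic Hamiltonian per electron is
\begin{equation}\label{eq:Hel}
\He(X)=\frac1{N_e}\sum_{j=1}^{N_e}-\frac{h^2}2\Delta_{y_j}+\frac1{\vep^2}\F[\mu_X-\mu_Y],\qquad h=N_e^{-1/3},
\end{equation}
acting on antisymmetric functions. Let $E(X)$ be its ground state energy. The Born--Oppenheimer dynamics of the nuclei is
\begin{equation}\label{eq:BO}
i\hbar\p_t\Psi=\Big(-\frac{\hbar^2}2\Delta_X+NU(X)\Big)\Psi,\qquad U(X)=E(X)-g\F[\mu_X].
\end{equation}
The parameter
\[
\ka=\vep^{-2}N^{-2/3},
\]
which is the one appearing in \cite{Ros}, is here a fixed multiple of the Wigner--Seitz radius. Thus $\ka$ is small when the density is high, regardless of $N$.

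Theorem \ref{thm:main} shows that the density and current of \eqref{eq:BO} follow any regular solution of \eqref{eq:EP} for which they are initially prepared. The squared error is $O(\ka^{1/8}+\vep^2+\hbar^2)$ plus the initial error, with constants independent of $N$. In particular, one may send $N\to\infty$ at fixed microscopic density and only afterwards let the density grow.

Theorem \ref{thm:full} concerns the Schr\"odinger equation of both species,
\begin{equation}\label{eq:full}
i\hbar\p_t\Phi=\Big(-\frac{\hbar^2}2\Delta_X+N\big(\He(X)+A-g\F[\mu_X]\big)\Big)\Phi .
\end{equation}
Here $A$ is a generic finite-rank operator on the electronic space, of arbitrarily small norm. If the mass ratio tends to zero first, which means $\hbar\to0$ at fixed $N$ and $\vep$, then \eqref{eq:full} also leads to \eqref{eq:EP}. In this statement the electrons are put in their ground state only at time zero.

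These results have limits. We do not justify the Born--Oppenheimer approximation uniformly in $N$, so we do not reach \eqref{eq:full} at a fixed mass ratio. The electrons are nonrelativistic, and the flow must be free of shocks. The nuclei must be cold; for warm point charges in three dimensions even the classical mean-field limit is open \cite{DJ,NN}.

\subsection{Comments on the proof}
We prove a Gronwall estimate for a quantum modulated energy of the type used in \cite{GP,Ros}. Its potential part is essentially $U(X)$ minus the linearization of the fluid energy at $n$, in the spirit of Dafermos' relative entropy \cite{Daf}. As usual, everything depends on bounding the derivative of this quantity when the nuclei are transported by $u$.

We compute that derivative by transporting the electrons along with the nuclei. The Coulomb contribution is a commutator of the kind studied by Serfaty \cite{Ser}. We need a version of her estimate for unbounded backgrounds, and obtain it from the electrostatic inequality of Lieb and Yau \cite{LY2}.

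The kinetic contribution is the main difficulty. Its traceless part is linear in the deformation of the Fermi surface, whereas the energy is quadratic in that deformation. An energy bound therefore controls it only by the square root of the modulated energy, which does not close a Gronwall argument. This is the closure problem for which \cite{OVY,NY} invoke ergodicity. We use minimality instead. Since the nuclei may cluster in any way, we do not attempt to approximate $E(X)$ by a Thomas--Fermi energy. We rearrange only the electrons of bounded momentum into a Fermi ball at each point, in a way that conserves charge locally. This changes the Coulomb energy very little, whatever $X$ is, so the ground state must already be nearly isotropic at bounded momenta. The remaining electrons are paid for linearly by the modulated energy.

\subsection{Organization of article}
Section \ref{sec:pres} fixes the setting and states the theorems. Section \ref{sec:proof} proves them; the isotropy estimate is Proposition \ref{prop:iso}.

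\section{Presentation of results}\label{sec:pres}
\subsection{Basic notation}
We write $\|\cdot\|_p$ for the $L^p$ norm, $w_\pm=\max(\pm w,0)$, and $\cO\subset\R^{3N}$ for the set of configurations of distinct points. For a positive definite kernel $K$, put $\|\nu\|_K^2=\iint K(x-y)\,d\nu\,d\nu$. Thus $\|\cdot\|_V$ is the $\dot H^{-1}$ norm. For a Lipschitz vector field $u$, put
\[
\Cm_u[\nu]=\frac12\iint_{x\ne y}(u(x)-u(y))\cdot\nabla V(x-y)\,d\nu(x)\,d\nu(y).
\]
Constants $c,C$ may depend on $Z$, $g$ and the fluid solution, but not on $N,\vep,\hbar$ or $X$. We always assume $\vep,\ka\le1$ and set
\[
\delta=\ka^{1/8}+\vep^2 .
\]

\subsection{Quantum setup}
Let $\gamma$ be a one-body density matrix on $L^2(\R^3;\mathbb C^2)$ with $0\le\gamma\le1$. We write $\rho_\gamma$ for its spin-summed density divided by $N_e$. For a symmetric matrix field $S(x)$ and $D=-i\nabla$, let
\[
\Tk_S(\gamma)=\frac{h^2}{N_e}\sum_{\alpha,\beta}\Tr(\gamma D_\alpha S_{\alpha\beta}D_\beta),\qquad \Tk(\gamma)=\Tk_{I/2}(\gamma).
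\]
We use the following known results; see also \cite{LS}.
\begin{itemize}
\item (Zhislin \cite{Zhi}.) Since the system is neutral, $E(X)$ is an isolated eigenvalue of finite multiplicity for every $X\in\cO$.
\item (Lieb--Thirring \cite{LT}.) $\int\rho_\gamma^{5/3}\le C\,\Tk(\gamma)$.
\item (Lieb's variational principle \cite{Lie}.) If $0\le\gamma\le1$ and $\Tr\gamma=N_e$, then
\begin{equation}\label{eq:Lieb}
E(X)\le\Tk(\gamma)+\vep^{-2}\F[\mu_X-\rho_\gamma].
\end{equation}
\item (Lieb--Yau \cite{LY2}.) Let $X$ consist of $K\ge2$ distinct points with nearest neighbour distances $d_i$, and let $\rho\in L^{5/3}$ be a probability density. Then
\begin{equation}\label{eq:LY}
4\pi\F[\mu_X-\rho]+\frac1K\int\frac{\rho(x)}{\operatorname{dist}(x,X)}\,dx\ge\frac1{4K^2}\sum_i\frac1{d_i}.
\end{equation}
\end{itemize}
By Hardy's inequality, $E-\vep^{-2}\F[\mu_X]$ is bounded and Lipschitz in $X$, with constants depending on $N$ and $\vep$. Hence the Hamiltonian in \eqref{eq:BO} is self-adjoint on $H^2(\R^{3N})$, and $U$ is differentiable almost everywhere.

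We describe the fluid by its enthalpy $w$, which is allowed to be negative in the vacuum. Set
\[
n=\frac{(2w_+)^{3/2}}{3\pi^2},\qquad P=\frac25wn,\qquad \mathfrak r=\p_tu+u\cdot\nabla u+\nabla w-g\nabla V*n .
\]

\begin{mydef}\label{def:flow}
A \emph{regular flow} on $[0,T]$ is a pair $(w,u)$ of bounded $C^1$ functions on $[0,T]\times\R^3$ with bounded first derivatives, such that $\nabla^2u$ is bounded and continuous, $\nabla w,\nabla^2u\in L^\infty_tL^2_x$, the set $\{w>0\}$ is bounded, $\int n=1$, and
\begin{equation}\label{eq:flow}
\big|\p_tw+u\cdot\nabla w+\tfrac23w\dv u\big|+|\mathfrak r|^2\le Cw_- .
\end{equation}
\end{mydef}
On $\{w>0\}$, condition \eqref{eq:flow} is exactly \eqref{eq:EP}. It implies $\p_tn+\dv(nu)=0$ everywhere.

Let $W$ be the kernel with Fourier transform $|\eta|^{-2}e^{-R^2|\eta|^2}$, where $R>0$ depends only on $g$ and is fixed in the proof of Proposition \ref{prop:key}. Define
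\begin{equation}\label{eq:F}
\cF(t,X)=E(X)-\int w\,d\mu_X+\int P\,dx-g\F[\mu_X-n]+(g+1)\|\mu_X-n\|_W^2 .
\end{equation}
With $\uu=(u(t,x_i))_{i\le N}$ and $\pi=-i\hbar\nabla_X-\uu$, the \emph{quantum modulated energy} is
\begin{equation}\label{eq:G}
\G^t=\frac1{2N}\|\pi\Psi^t\|^2+\langle\Psi^t,\cF(t,\cdot)\Psi^t\rangle .
\end{equation}
The one-particle current $j_N$ is defined by $\int\phi\cdot j_N=\frac\hbar N\sum_i\im\int\phi(x_i)\cdot\overline\Psi\nabla_{x_i}\Psi$.

\subsection{Main theorems}
\begin{thm}\label{thm:main}
Fix $Z\in\mathbb N$, $g\ge0$ and a regular flow on $[0,T]$. There are $c_*,C_*,C>0$ with the following property. Let $\vep,\ka\le c_*$ and $\hbar>0$, and let $\Psi^t$ solve \eqref{eq:BO} with normalized initial datum in $H^2$. Put $\Delta=\G^0+C_*\delta+\hbar^2$. Then for $0\le t\le T$,
\begin{equation}\label{eq:main}
\frac1{2N}\|\pi\Psi^t\|^2\le\G^t+C_*\delta\le e^{Ct}\Delta .
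\end{equation}
Moreover, for every scalar $\phi$ and vector field $\boldsymbol\phi$ in $C^1_c(\R^3)$,
\begin{equation}\label{eq:conv}
\int\Big|\int\phi\,d(\mu_X-n^t)\Big|^2|\Psi^t(X)|^2dX+\Big|\int\boldsymbol\phi\cdot(j_N^t-n^tu^t)\Big|^2\le C_{\phi,\boldsymbol\phi}\,\Delta .
\end{equation}
There exist symmetric, and also antisymmetric, initial data with
\begin{equation}\label{eq:data}
\G^0\le C(\ka^{1/2}+\vep^2+\hbar^2N^{2/3}).
\end{equation}
\end{thm}

Since \eqref{eq:G} is linear in the density matrix, the estimates extend to mixed states.

\begin{remark}[Physical units]
Let $L$ be the size of the body, $a_0$ the Bohr radius, and $m_{\rm e},m_{\rm n}$ the electron and nuclear masses. Measure energies in units of the squared Planck constant times $N_e^{2/3}/(m_{\rm e}L^2)$. The physical Hamiltonian then takes the above form, with
\[
\ka=4\pi Z^{2/3}\,\frac{LN_e^{-1/3}}{a_0},\qquad \hbar^2=\frac{m_{\rm e}}{Zm_{\rm n}}N_e^{-2/3}.
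\]
In the thermodynamic limit, $\ka$ and the mass ratio stay fixed and $\vep,\hbar\sim N^{-1/3}$. As in \cite{LY1}, the gravitational constant is scaled to keep $g$ fixed. For the data \eqref{eq:data} we get $\limsup_{N\to\infty}\Delta\le C(\ka^{1/8}+m_{\rm e}/m_{\rm n})$. Some error must be expected at fixed $\ka$, because exchange and lattice energies then correct the pressure law. We do not expect the exponent $1/8$ to be sharp.
\end{remark}

\begin{remark}[Admissible flows]
Makino's symmetrization \cite{Mak} produces regular flows, locally in time, from smooth compactly supported data $(\sqrt w,u)$ of unit mass. Stars with a physical vacuum boundary, as in \cite{GL}, are also covered. Indeed, suppose that $w,u$ are $C^2$ up to the $C^2$ boundary of the fluid region and that $\nabla w\neq0$ there. Extend them as $C^2$ functions that are constant near infinity, with $w<0$ outside the fluid. Both residuals in \eqref{eq:flow} are then bounded, Lipschitz in $x$, and zero in the fluid, so \eqref{eq:flow} holds. The use of $w_-$ to control particles outside the fluid is modelled on the confinement term in \cite{RS}.
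\end{remark}

To state the second result, define for $(X,\Xi)\in\cO\times\R^{3N}$
\[
\G_{\rm cl}(t,X,\Xi)=\frac1{2N}|\Xi-\uu|^2+\cF(t,X).
\]
Fix a normalized Schwartz function $a$ on $\R^{3N}$, and let
\[
\varphi_\hbar^0(X)=\hbar^{-3N/4}a\big(\hbar^{-1/2}(X-X^0)\big)e^{i\Xi^0\cdot X/\hbar}.
\]

\begin{thm}\label{thm:full}
In the setting of Theorem \ref{thm:main}, fix $N$ and $\vep$ with $\vep,\ka\le c_*$, and a compact set $\mathcal B\subset\cO\times\R^{3N}$. There are a finite-dimensional space $\mathcal V$ of electronic states and $\beta>0$ such that the following holds for almost every self-adjoint $A$ on $\mathcal V$ (extended by zero) with $\|A\|<\beta$, and almost every $(X^0,\Xi^0)\in\mathcal B$.

The ground state $\Omega^0$ of $\He(X^0)+A$ is simple. If $\Phi^t$ solves \eqref{eq:full} with $\Phi^0=\varphi^0_\hbar\otimes\Omega^0$, then for $0\le t\le T$ and $b\in C_c^\infty(\R^6)$,
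\begin{multline*}
\limsup_{\hbar\to0}\Big|\frac1N\sum_i\big\langle\Phi^t,b^{\rm Weyl}(x_i,\hbar D_{x_i})\Phi^t\big\rangle-\int b(x,u^t(x))\,n^t(x)\,dx\Big|^2\\
\le C_b\big(\G_{\rm cl}(0,X^0,\Xi^0)+C_*\delta\big),
\end{multline*}
with $C_b$ independent of $N$ and $\vep$. The data with $\G_{\rm cl}(0,X^0,\Xi^0)\le C(\ka^{1/2}+\vep^2)$ form a set of positive measure.
\end{thm}

\section{Main proof}\label{sec:proof}
\subsection{Time derivative}
Let $\cD=\p_t+\uu\cdot\nabla_X$, and define $\mathsf b=(\mathsf b_i)_{i\le N}$ by
\[
\mathsf b_i=-\mathfrak r(x_i)+2(g+1)\,\nabla W*(\mu_X-n)(x_i).
\]

\begin{prop}\label{prop:dt}
For solutions of \eqref{eq:BO} in $H^2$,
\begin{multline}\label{eq:dt}
\frac{d\G}{dt}=-\frac1N\re\langle\pi\Psi,(\nabla\uu)\pi\Psi\rangle+\frac1N\re\langle\mathsf b\Psi,\pi\Psi\rangle\\
+\frac\hbar{2N}\im\langle(\nabla\dv\uu)\Psi,\pi\Psi\rangle+\langle\Psi,(\cD\cF)\Psi\rangle .
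\end{multline}
\end{prop}
\begin{proof}
Let $\varrho=|\Psi|^2$, $J=\hbar\im(\overline\Psi\nabla\Psi)$ and $\Lambda=\cF-U$. The function $\Lambda$ is $C^1$ with bounded derivatives, and \eqref{eq:F} gives $N\nabla_X\Lambda-\cD\uu=\mathsf b$. Up to the conserved energy, $\G$ equals
\[
-\frac1N\int\uu\cdot J+\int\Big(\frac{|\uu|^2}{2N}+\Lambda\Big)\varrho .
\]
We have $\p_t\varrho+\dv J=0$ and
\[
\frac d{dt}\int\uu\cdot J=\int\p_t\uu\cdot J+\hbar^2\re\int\Big(\nabla\overline\Psi\cdot(\nabla\uu)\nabla\Psi+\frac12\overline\Psi\,\nabla\dv\uu\cdot\nabla\Psi\Big)-N\int(\uu\cdot\nabla U)\varrho .
\]
The integrations by parts are justified by Hardy's inequality, since $|\nabla U|\le C_{N,\vep}(1+\sum_{i\ne j}|x_i-x_j|^{-2})$. To conclude, substitute $\overline\Psi\pi\Psi=J-\uu\varrho-i\hbar\re(\overline\Psi\nabla\Psi)$ and
\[
\re(\overline{\pi\Psi}\otimes\pi\Psi)=\hbar^2\re(\nabla\overline\Psi\otimes\nabla\Psi)-\uu\otimes J-J\otimes\uu+\varrho\,\uu\otimes\uu.\qedhere
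\]
\end{proof}

\subsection{Functional inequalities}
Let $X$ consist of $K\ge2$ distinct points, and let $\rho\in L^{5/3}$ be a probability density. Put $r_i=\min(K^{-1/3},d_i/2)$, so that the open balls $B_i=B(x_i,r_i)$ are disjoint. Let $\sigma_i$ be the uniform probability measure on $B_i$, and set
\[
\mu^r_X=\frac1K\sum_i\sigma_i,\qquad \Nn(X,\rho)=\|\mu_X^r-\rho\|_V^2+\frac1{K^2}\sum_i\frac1{r_i},\qquad \epsilon=K^{-2/3}(1+\|\rho\|_{5/3}).
\]
The next lemma follows the smearing and stress tensor argument of \cite{Ser}, with \eqref{eq:LY} in place of an $L^\infty$ bound on $\rho$.

\begin{lemma}\label{lem:coul}
With absolute constants, for bounded Lipschitz $\phi$ and $u$,
\begin{gather}
c\,\Nn(X,\rho)-C\epsilon\le\F[\mu_X-\rho]\le\tfrac12\Nn(X,\rho),\label{eq:Ca}\\
\Big|\int\phi\,d(\mu_X-\rho)\Big|\le K^{-1/3}\|\nabla\phi\|_\infty+\|\nabla\phi\|_2\,\Nn(X,\rho)^{1/2},\label{eq:Cb}\\
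|\Cm_u[\mu_X-\rho]|\le C\|\nabla u\|_\infty\big(\Nn(X,\rho)+\epsilon\big).\label{eq:Cc}
\end{gather}
\end{lemma}
\begin{proof}
Splitting at distance $K^{-1/3}$ from $X$ and using H\"older's inequality gives
\begin{equation}\label{eq:near}
\frac1K\int\frac{\rho}{\operatorname{dist}(\cdot,X)}\le K^{-2/3}+\frac{\|\rho\|_{5/3}}K\Big(K\int_{|x|<K^{-1/3}}|x|^{-5/2}\Big)^{2/5}\le C\epsilon .
\end{equation}
Let $f_i=V(\cdot-x_i)-V*\sigma_i$. By Newton's theorem, $f_i$ is nonnegative and supported in $\overline{B_i}$, where $f_i+|x-x_i||\nabla f_i|\le C/|x-x_i|$. The same theorem gives
\[
\F[\mu_X-\rho]=\frac12\|\mu_X^r-\rho\|_V^2-\frac{3}{20\pi K^2}\sum_i\frac1{r_i}-\frac1K\sum_i\int f_i\rho .
\]
This proves the upper bound in \eqref{eq:Ca}. The last term is $O(\epsilon)$ by \eqref{eq:near}. By \eqref{eq:LY} and \eqref{eq:near}, $K^{-2}\sum_ir_i^{-1}\le C(\F[\mu_X-\rho]+C\epsilon)$. The lower bound follows. Inequality \eqref{eq:Cb} follows on inserting $\mu_X^r$.

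For \eqref{eq:Cc}, we may assume by approximation that $\rho\in C_c^\infty$. Let $\varphi=V*(\mu_X^r-\rho)$, so that
\begin{equation}\label{eq:pot}
V*(\mu_X-\rho)=\varphi+\frac1K\sum_if_i .
\end{equation}
By the mean value property, the gradient at $x_i$ of $V*(\mu_X-\frac1K\delta_{x_i}-\rho)$ is $\int\nabla\varphi\,d\sigma_i+\int\rho\nabla f_i$. Therefore
\[
\Cm_u[\mu_X-\rho]=\int u\cdot\nabla\varphi\,d(\mu_X^r-\rho)+\frac1K\sum_i\int(u(x_i)-u)\cdot(\nabla\varphi\,d\sigma_i+\rho\nabla f_i\,dx).
\]
The first term equals $\int\nabla u:(\nabla\varphi\otimes\nabla\varphi-\frac12|\nabla\varphi|^2I)$, and $\|\nabla\varphi\|_2^2\le\Nn$. The terms containing $\sigma_i$ are bounded by
\[
C\|\nabla u\|_\infty K^{-1}\sum_ir_i^{-1/2}\|\nabla\varphi\|_{L^2(B_i)}\le C\|\nabla u\|_\infty\Nn .
\]
The terms containing $f_i$ are bounded by $C\|\nabla u\|_\infty\epsilon$, by \eqref{eq:near}.
\end{proof}

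We next recall the coherent state calculus, as used for instance in \cite{Lie2}. Fix a real radial Schwartz function $\xi$ with $\|\xi\|_2=1$ and $\hat\xi$ supported in the unit ball. Set
\[
\ell=\vep\ka^{1/4},\qquad\xi_\ell=\ell^{-3/2}\xi(\cdot/\ell),\qquad e_{x,p}(y)=\xi_\ell(y-x)e^{ip\cdot y/h},\qquad d\omega=\frac{2\,dx\,dp}{(2\pi)^3}.
\]
Since $h\le N^{-1/3}=\vep\ka^{1/2}$, each of $\ell$, $\ell/\vep$ and $h/\ell$ is at most $\ka^{1/4}$. The distribution of $hD$ in the state $e_{x,p}$ is $\Theta(\cdot-p)$, where $\Theta$ is a radial probability density supported in the ball of radius $h/\ell\le1$.

Let $0\le\gamma\le1$ with $\Tr\gamma\le N_e$, and let $m_\gamma(x,p)\in[0,1]$ be the spin average of $\langle e_{x,p},\gamma e_{x,p}\rangle$. The $x$-marginal of $m_\gamma\,d\omega$ is $\rho_\gamma*\xi_\ell^2$, and
\begin{gather}
0\le\int\tfrac12|p|^2m_\gamma\,d\omega-\Tk(\gamma)\le C\ka^{1/2},\label{eq:H1}\\
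\Big|\int S(x):p\otimes p\;m_\gamma\,d\omega-\Tk_S(\gamma)\Big|\le C\|S\|_{W^{1,\infty}}\ka^{1/4}(1+\Tk(\gamma)).\label{eq:H2}
\end{gather}
To see this, apply Plancherel's theorem in $p$ to $\xi_\ell(\cdot-x)\psi$ for each eigenfunction $\psi$ of $\gamma$, and expand the derivatives. When both derivatives fall on $\psi$, we obtain $\Tk_{S*\xi_\ell^2}(\gamma)$, and $|S*\xi_\ell^2-S|\le C\ell\|\nabla S\|_\infty$. The other terms are $O(h\ell^{-1}\Tk^{1/2})$ and $O(h^2\ell^{-2})$, and the cross terms vanish for constant $S$.

Conversely, a symbol $0\le s(x,p)\le1$ defines the spin-independent operator
\[
\Gamma_s=(2\pi h)^{-3}\int s\,|e_{x,p}\rangle\langle e_{x,p}|\,dx\,dp,\qquad 0\le\Gamma_s\le1 .
\]

\subsection{Isotropy of the electronic stress}\label{ssec:iso}
Fix $t$, $X\in\cO$ and a ground state $\Omega$ of $\He(X)$. Write $\langle\cdot\rangle$ for expectation in $\Omega$, let $\gamma$ be its one-body density matrix, and put
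\[
\rho=\rho_\gamma,\qquad\tilde\rho=\rho*\xi_\ell^2,\qquad m=m_\gamma,\qquad\Tk=\Tk(\gamma).
\]
Since $\langle\mu_Y\rangle=\rho$, expanding the quadratic form gives
\begin{equation}\label{eq:split}
\langle\F[\mu_X-\mu_Y]\rangle=\F[\mu_X-\rho]+\langle\F[\mu_Y-\rho]\rangle ,
\end{equation}
and the same identity holds for $\Cm_u$.

The local Fermi sea $m_w=\mathbf 1_{|p|^2<2w(x)}$ has $x$-marginal $n$, and the $x$-marginal of $(w-\frac12|p|^2)m_w\,d\omega$ is $P$. Define
\begin{align*}
\cR&=\int\big(\tfrac12|p|^2-w\big)(m-m_w)\,d\omega=\int\tfrac12|p|^2m\,d\omega-\int w\tilde\rho+\int P,\\
\cE&=\cR+\vep^{-2}\Nn(X,\rho)+\vep^{-2}\langle\Nn(Y,\rho)\rangle .
\end{align*}
The integrand in the first formula for $\cR$ is nonnegative, because $0\le m\le1$. By \eqref{eq:H1} and the Lieb--Thirring inequality,
\begin{equation}\label{eq:apriori}
\Tk+\|\rho\|_{5/3}^{5/3}\le C(1+\cR).
\end{equation}
In particular, whenever Lemma \ref{lem:coul} is applied to $(X,\rho)$ or $(Y,\rho)$, we have $\vep^{-2}\epsilon\le C\ka(1+\cE)$.

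\begin{prop}\label{prop:iso}
For every bounded field $S(x)$ of traceless symmetric matrices,
\[
\Big|\int S(x):p\otimes p\;m\,d\omega\Big|\le C\|S\|_\infty\big(\cE+\ka^{1/8}\big).
\]
\end{prop}
\begin{proof}
\emph{Step 1: a competitor.} Let $p_0=2+2\|w\|_\infty^{1/2}$. Choose smooth radial functions $\chi,\zeta\ge0$ with $\chi^2+\zeta^2=1$, such that $\chi=1$ for $|p|\le p_0$ and $\chi=0$ for $|p|\ge p_0+1$. We use the same letters for $\chi(hD)$ and $\zeta(hD)$. Set
\[
\gamma_1=\chi\gamma\chi,\qquad m_1=m_{\gamma_1},\qquad\theta(p)=\|\chi e_{x,p}\|^2=(\chi^2*\Theta)(p).
\]
Then $\theta$ is radial and $0\le m_1\le\theta$. We have $\theta=1$ and $m_1=m$ for $|p|\le p_0-1$, while $\theta=0$ for $|p|\ge p_0+2$. Let $k(x)\in[0,p_0+2]$ be the least radius for which $s=\mathbf 1_{|p|<k(x)}$ satisfies
\begin{equation}\label{eq:mass}
\int\theta(p)s(x,p)\,dp=\int m_1(x,p)\,dp .
\end{equation}
Define $\gamma_2=\chi\Gamma_s\chi$ and $\gamma'=\zeta\gamma\zeta+\gamma_2$. Then $0\le\gamma'\le\zeta^2+\chi^2=1$. By \eqref{eq:mass}, $\Tr\gamma_2=\Tr\gamma_1$, so $\Tr\gamma'=N_e$.

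\emph{Step 2: the charge moves only a distance $\ell$.} We claim that $q=\rho_{\gamma'}-\rho$ satisfies
\begin{equation}\label{eq:q}
\|q\|_2\le C,\qquad\|q\|_V\le C\ell .
\end{equation}
Write $q=\rho_{\gamma_2}-\rho_{\gamma_1}-q_0$, where $\int\phi q_0=N_e^{-1}\Tr\gamma(\phi-\chi\phi\chi-\zeta\phi\zeta)$.

In Fourier variables, the operator $\phi-\chi\phi\chi-\zeta\phi\zeta$ has a kernel proportional to
\[
\hat\phi(\eta-\eta')\big[(\chi(h\eta)-\chi(h\eta'))^2+(\zeta(h\eta)-\zeta(h\eta'))^2\big].
\]
The bracket is at most $C\min(1,h|\eta-\eta'|)$, and it vanishes unless $h|\eta|$ or $h|\eta'|$ is at most $p_0+1$. So the Hilbert--Schmidt norm of this operator is at most $Ch^{-3/2}\min(\|\phi\|_2,h\|\nabla\phi\|_2)$. That of $\gamma$ is at most $h^{-3/2}$, and $N_e^{-1}=h^3$. Hence $\|q_0\|_2\le C$ and $\|q_0\|_V\le Ch$.

Since $\gamma_1,\gamma_2\le\chi^2$, their densities are bounded pointwise by $C$. They have mass at most one, so they are bounded in $L^2$. In particular $\|\rho_{\gamma_1}-\rho_{\gamma_1}*\xi_\ell^2\|_V\le C\ell$.

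Finally, let $K_p=|\chi e_{0,p}|^2$, which has integral $\theta(p)$. By \eqref{eq:mass},
\[
\int\phi\,(\rho_{\gamma_2}-\rho_{\gamma_1}*\xi_\ell^2)=\int s(x,p)\int\big(\phi(x+z)-\phi(x)\big)K_p(z)\,dz\,d\omega .
\]
We have $\int s\theta\,d\omega\le1$. Commuting $z$ with $\chi$ gives $\int|z|^2K_p\le C(\ell^2+h^2)$, and $K_p=0$ for $|p|\ge p_0+2$. By Cauchy--Schwarz, the last display is at most $C\ell\|\nabla\phi\|_2$ in absolute value. Since $h\le\ell$, this proves \eqref{eq:q}.

\emph{Step 3: minimality.} In the notation of \eqref{eq:pot},
\[
\F[\mu_X-\rho_{\gamma'}]-\F[\mu_X-\rho]=-\int q\Big(\varphi+\frac1N\sum_if_i\Big)+\frac12\|q\|_V^2 .
\]
Here $\|\nabla\varphi\|_2\le\vep\cE^{1/2}$. The $f_i$ have disjoint supports, so $\|N^{-1}\sum_if_i\|_2^2\le CN^{-2}\sum_ir_i\le CN^{-4/3}$. By \eqref{eq:q}, the difference is at most
\[
C(\ell\vep\cE^{1/2}+N^{-2/3}+\ell^2)\le C\vep^2\ka^{1/4}(1+\cE).
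\]
Now compare $E(X)=\langle\He(X)\rangle$ with \eqref{eq:Lieb} for $\gamma'$. Using \eqref{eq:split}, and \eqref{eq:Ca} to bound $\langle\F[\mu_Y-\rho]\rangle$ from below, we obtain
\[
\Tk(\gamma_1)-\Tk(\gamma_2)=\Tk(\gamma)-\Tk(\gamma')\le C\ka^{1/4}(1+\cE).
\]
The support of $\Theta$ gives $\Tk(\gamma_2)\le\int\frac12|p|^2\theta s\,d\omega+C\ka^{1/4}$. Together with \eqref{eq:H1} for $\gamma_1$, this yields
\[
\int\big||p|^2-k^2\big|\,|m_1-\theta s|\,d\omega=\int|p|^2(m_1-\theta s)\,d\omega\le C\ka^{1/4}(1+\cE).
\]
The equality holds by \eqref{eq:mass} and because $m_1-\theta s$ has the sign of $|p|-k$.

\emph{Step 4: conclusion.} Let $\lambda=\ka^{1/8}$. Where $||p|^2-k^2|\ge\lambda k^2$, we have $|p|^2\le2\lambda^{-1}||p|^2-k^2|$. For each $x$, the remaining set of momenta has volume at most $C\lambda k^3$, and $|p|^2\le2k^2$ on it. Also $k^5\le C\min(k,p_0-1)^3\le C\int\theta s\,dp$, so $\int k^5dx\le C$. Therefore
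\[
\int|p|^2|m_1-\theta s|\,d\omega\le C\ka^{1/8}(1+\cE).
\]
On $|p|\le p_0-1$ we have $m=m_1$, and the radial function $\theta s$ integrates to zero against $S:p\otimes p$. This region thus contributes at most $C\|S\|_\infty\ka^{1/8}(1+\cE)$. On $|p|>p_0-1$ we have $m_w=0$ and $|p|^2\le4(\frac12|p|^2-w)$. That region contributes at most $C\|S\|_\infty\cR$.
\end{proof}

\subsection{Gronwall argument}
We keep the notation of Section \ref{ssec:iso} and put $Q=\|\mu_X-n\|_W^2$.

\begin{prop}\label{prop:key}
There are $c_*,C_*,C>0$ such that for $\vep,\ka\le c_*$, all $t\in[0,T]$ and all $X\in\cO$,
\begin{equation}\label{eq:coer}
\delta+\cE+Q+\Nn(X,n)+\int w_-\,d\mu_X+\frac{|\mathsf b|^2}N\le C(\cF+C_*\delta).
\end{equation}
At every point where $E$ is differentiable,
\begin{equation}\label{eq:transp}
|\cD\cF|\le C(\cF+C_*\delta).
\end{equation}
\end{prop}
The term $\cR$ in \eqref{eq:coer} shows that the electrons fill the local Fermi sea $m_w$ whenever $\cF$ is small.
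\begin{proof}
\emph{Step 1: coercivity without gravity.} By \eqref{eq:Cb}, for bounded Lipschitz $\phi$,
\begin{equation}\label{eq:neutral}
\Big|\int\phi\,d(\mu_X-\tilde\rho)\Big|\le C\ka^{1/4}\|\nabla\phi\|_\infty+\vep\cE^{1/2}\|\nabla\phi\|_2 .
\end{equation}
Let $\cF_0$ be the sum of the first three terms of \eqref{eq:F}. By \eqref{eq:split},
\[
\cF_0=\cR+\Big(\Tk-\int\tfrac12|p|^2m\,d\omega\Big)+\int w\,d(\tilde\rho-\mu_X)+\frac{\F[\mu_X-\rho]+\langle\F[\mu_Y-\rho]\rangle}{\vep^2}.
\]
Hence \eqref{eq:Ca}, \eqref{eq:H1} and \eqref{eq:neutral} give, with an absolute constant $c_0>0$,
\begin{equation}\label{eq:F0}
\cF_0\ge c_0\cE-C\ka^{1/4}(1+\cE)-C\vep\cE^{1/2}.
\end{equation}

\emph{Step 2: gravity.} Let $\tau(r)=\frac3{10}(3\pi^2)^{2/3}r^{5/3}$, so that $\tau'(n)=w_+$ and $P=wn-\tau(n)$. The bathtub principle and the convexity of $\tau$ give
\begin{equation}\label{eq:bath}
\cR\ge\int\big(\tau(\tilde\rho)-w\tilde\rho+P\big)\ge c\int\frac{(\tilde\rho-n)^2}{(\tilde\rho+n)^{1/3}}+\int w_-\tilde\rho .
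\end{equation}
Since $\int(\tilde\rho+n)=2$, H\"older's inequality yields $\|\tilde\rho-n\|_{3/2}^2\le C\cR$ with an absolute constant. Recall that $L^{3/2}\subset\dot H^{-1/2}$ and that $0\le\widehat{V-W}\le\min(|\eta|^{-2},R|\eta|^{-1})$. It follows that $\|\tilde\rho-n\|_{V-W}^2\le CR\,\cR$. In the same way,
\[
\|\rho-\tilde\rho\|_V^2\le C\ell\|\rho\|_{3/2}^2\le C\ell\|\rho\|_{5/3}^{5/3}\le C\ell(1+\cE).
\]
Also $\|\mu_X^r-\mu_X\|_W\le C_RN^{-1/3}$. Splitting $V=W+(V-W)$, we find, with an absolute constant $C_0$,
\begin{equation}\label{eq:Nn}
\Nn(X,n)\le2Q+(3\vep^2+C_0R)\cE+C\ka^{1/4}(1+\cE).
\end{equation}
Fix $R=c_0/(C_0(1+g))$. Since $\F[\mu_X-n]\le\frac12\Nn(X,n)$, inequalities \eqref{eq:F0} and \eqref{eq:Nn} show that, for small $c_*$,
\[
\cF\ge\tfrac14c_0\cE+Q-C\delta .
\]
This bounds the first three terms of \eqref{eq:coer}, and \eqref{eq:Nn} bounds the fourth. The fifth is bounded by \eqref{eq:bath} and \eqref{eq:neutral}. Cauchy--Schwarz in Fourier space gives
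\begin{equation}\label{eq:W}
\|\nabla^jW*(\mu_X-n)\|_2+\|\nabla^jW*(\mu_X-n)\|_\infty\le CQ^{1/2},\qquad j=1,2 .
\end{equation}
Together with \eqref{eq:flow}, this bounds $|\mathsf b|^2/N$.

\emph{Step 3: the derivative of $E$.} Let $\Upsilon_s$ be the flow of the frozen field $u(t,\cdot)$. Let $\Omega_s$ be the image of $\Omega$ under the unitary map induced by $\Upsilon_s$ in each electron variable. Then
\[
\langle\Omega_s,\He(\Upsilon_sX)\Omega_s\rangle\ge E(\Upsilon_sX),
\]
with equality at $s=0$. So the two sides have the same derivative there. After a change of variables, the Coulomb term on the left is the energy of the transported point charges, whose derivative is $\vep^{-2}\langle\Cm_u[\mu_X-\mu_Y]\rangle$. For the kinetic term, the same change of variables replaces $\nabla\Omega$ in each variable by
\[
(D\Upsilon_s)^{-\top}\big(\nabla\Omega-\tfrac12\Omega\,\nabla\log\det D\Upsilon_s\big).
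\]
With $\Sigma=\frac12(\nabla u+\nabla u^\top)$, dominated convergence gives
\[
\cD E=-\Tk_\Sigma(\gamma)+\frac{\Cm_u[\mu_X-\rho]+\langle\Cm_u[\mu_Y-\rho]\rangle}{\vep^2}+O(h\Tk^{1/2}).
\]
By \eqref{eq:Cc}, the Coulomb terms are $O(\cE+\ka)$. Apply \eqref{eq:H2} to $\Sigma$, and then Proposition \ref{prop:iso} to its traceless part. We obtain
\begin{equation}\label{eq:DE}
\cD E=-\frac23\int\dv u\;\tfrac12|p|^2m\,d\omega+O(\cE+\delta).
\end{equation}

\emph{Step 4: the other terms.} By \eqref{eq:flow}, and \eqref{eq:neutral} with $\phi=w\dv u$,
\[
-\cD\int w\,d\mu_X=\frac23\int w\dv u\;m\,d\omega+O\Big(\cE+\delta+\int w_-\,d\mu_X\Big).
\]
Since $dP/dw=n$ and $wn=\frac52P$,
\[
\frac d{dt}\int P=-\int\big(u\cdot\nabla P+\tfrac53P\dv u\big)=-\frac23\int P\dv u=\frac23\int\dv u\,\big(\tfrac12|p|^2-w\big)m_w\,d\omega .
\]
The main terms of these two identities and of \eqref{eq:DE} add up to
\[
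-\frac23\int\dv u\,\big(\tfrac12|p|^2-w\big)(m-m_w)\,d\omega ,
\]
which is $O(\cR)$ because the integrand of $\cR$ is nonnegative.

Finally, $n$ solves the continuity equation. So $\cD\F[\mu_X-n]=\Cm_u[\mu_X-n]$, which is $O(\Nn(X,n)+N^{-2/3})$ by \eqref{eq:Cc}. Likewise
\[
\cD Q=2\int u\cdot\nabla W*(\mu_X-n)\,d(\mu_X-n),
\]
which is $O(Q+\Nn(X,n)+N^{-2/3})$ by \eqref{eq:Cb} and \eqref{eq:W}. Now \eqref{eq:transp} follows from \eqref{eq:coer}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:pf1}
By \eqref{eq:coer}, $\cF+C_*\delta\ge0$, which is the first inequality in \eqref{eq:main}. In \eqref{eq:dt}, we have $\|\nabla\uu\|\le C$ and $|\nabla\dv\uu|^2\le CN$. Cauchy--Schwarz and Proposition \ref{prop:key} therefore give
\[
\frac{d\G}{dt}\le C(\G+C_*\delta+\hbar^2),
\]
and Gronwall's lemma proves \eqref{eq:main}. The density bound in \eqref{eq:conv} follows from \eqref{eq:Cb} and \eqref{eq:coer}. The current bound follows from
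\[
\int\boldsymbol\phi\cdot(j_N-nu)=\frac1N\sum_i\re\langle\boldsymbol\phi(x_i)\Psi,\pi_i\Psi\rangle+\Big\langle\Psi,\Big(\int\boldsymbol\phi\cdot u\,d(\mu_X-n)\Big)\Psi\Big\rangle .
\]

It remains to construct the data, so let $t=0$. The operator $\Gamma_{m_w}$ has trace $N_e$, density $n*\xi_\ell^2$, and kinetic energy $\int\tau(n)+O(\ka^{1/2})$. Moreover $\|n-n*\xi_\ell^2\|_V\le C\ell$. Using this operator in \eqref{eq:Lieb}, and Lemma \ref{lem:coul} for the remaining terms of \eqref{eq:F}, we get
\begin{equation}\label{eq:upper}
\cF(0,X)\le C\big(\vep^{-2}\Nn(X,n)+\ka^{1/2}+\vep^2\big).
\end{equation}

Draw points $x_i^0$ independently with density $n$. Then $\mathbb E\,\F[\mu_{X^0}-n]=-\frac1N\F[n]\le0$, so $\mathbb E\,\Nn(X^0,n)\le CN^{-2/3}$ by \eqref{eq:Ca}. Also $\mathbb P(r_i<r)\le CNr^3$ for $r\le N^{-1/3}$, so $\mathbb E\,r_i^{-2}\le CN^{2/3}$. With probability at least $\frac12$, therefore,
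\begin{equation}\label{eq:good}
\Nn(X^0,n)\le CN^{-2/3},\qquad\frac1N\sum_ir_i^{-2}\le CN^{2/3}.
\end{equation}

Fix such an $X^0$ and a normalized radial $\alpha\in C_c^\infty(B(0,1))$. Let $\Psi^0$ be the normalized symmetric or antisymmetric product of the orbitals
\[
r_i^{-3/2}\alpha\big((x-x_i^0)/r_i\big)e^{iu(x_i^0)\cdot x/\hbar}.
\]
These have disjoint supports, so there are no exchange terms. The kinetic part of $\G^0$ is at most $C(\hbar^2N^{2/3}+N^{-2/3})$. By Newton's theorem, the expectation of $\F[\mu_X-n]$ in $\Psi^0$ is at most $\F[\mu_{X^0}-n]+CN^{-2/3}$. By \eqref{eq:Ca}, the expectation of $\Nn(X,n)$ is then at most $CN^{-2/3}$, and \eqref{eq:upper} gives \eqref{eq:data}.\qed

\subsection{Proof of Theorem \ref{thm:full}}
We use the dimension count of von Neumann and Wigner \cite{vNW} to avoid level crossings, and then a wave packet argument in the manner of Hagedorn \cite{Hag}. In this subsection $N$ and $\vep$ are fixed, and constants may depend on them except in Step 3. We decrease $c_*$ so that $\vep^{-2}>g$. Let $E_A(X)$ be the ground state energy of $\He(X)+A$, and let $U_A=E_A-g\F[\mu_X]$.

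\emph{Step 1: the crossing set.} For $\|A\|\le1$, conservation of energy confines solutions of
\begin{equation}\label{eq:cl}
\dot X=\Xi,\qquad\dot\Xi=-N\nabla U_A(X)
\end{equation}
that start in $\mathcal B$ to a compact set $\mathcal K\subset\cO$, with $|\Xi|\le v_*$, up to time $T$. Let $\mathcal K'\subset\cO$ be a compact neighbourhood of $\mathcal K$.

Near any $X^*\in\cO$ we use Hunziker's distortion \cite{Hun}. Let $\mathcal U_X$ be the unitary induced by
\[
y\mapsto y+\sum_i(x_i-x_i^*)\vartheta_i(y),\qquad\vartheta_i\in C_c^\infty,\quad\vartheta_i(x_j^*)=\delta_{ij}.
\]
This fixes the Coulomb singularities, so $\mathcal U_X^*\He(X)\mathcal U_X$ is a smooth function of $X$ with values in the bounded operators $H^2\to L^2$. The same holds after adding an operator $A$ with a $C_c^\infty$ kernel.

It follows that the normalized ground states for $X\in\mathcal K'$ form a compact subset of $L^2$. Choose a finite-dimensional space $\mathcal V$ of antisymmetric $C_c^\infty$ functions that lies within distance $\frac14$ of each of them. By compactness, if $\|A\|<\beta$ with $\beta$ small, then $E_A(X)$ is an isolated eigenvalue of finite multiplicity for all $X\in\mathcal K'$. Moreover, the projection onto $\mathcal V$ is injective on its eigenspace.

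Suppose that the multiplicity at $(X,A)$ is $k\ge2$, with orthonormal eigenvectors $\Omega_1,\dots,\Omega_k$. Nearby, the lowest $k$ eigenvalues are those of a smooth Hermitian $k\times k$ matrix. Its differential in $A$ at the base point is $\dot A\mapsto(\langle\Omega_i,\dot A\Omega_j\rangle)_{i,j}$. This map is onto, because the projections of the $\Omega_i$ on $\mathcal V$ are linearly independent. Thus the set where the multiplicity equals $k$ is a submanifold of codimension $k^2-1\ge3$. By Sard's theorem, for almost every $A$, the compact set $\mathcal S$ of those $X\in\mathcal K$ with a degenerate ground state lies in a countable union of submanifolds of codimension at least $3$. Fix such an $A$.

\emph{Step 2: almost every trajectory avoids $\mathcal S$.} The flow \eqref{eq:cl} is smooth and volume preserving until it reaches $\mathcal S$. Cover $\mathcal S$ by finitely many open balls with radii $\varrho_l\le1$ such that $\sum_l\varrho_l^{3N-1}$ is as small as we like. A trajectory that reaches $\mathcal S$ by time $T$ either starts in one of the doubled balls, or spends time at least $\varrho_l/v_*$ in the $l$-th doubled ball for some $l$. By Liouville's theorem and Markov's inequality, such initial data have measure at most $C\sum_l\varrho_l^{3N-1}$. They therefore form a null set. Fix $(X^0,\Xi^0)$ outside it.

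\emph{Step 3: the classical estimate.} Proposition \ref{prop:key} remains true on $\mathcal K'$ with $E_A$ in place of $E$. Indeed, a ground state of $\He(X)+A$ minimizes $\He(X)$ up to $2\|A\|$. The only new term in the derivative of $E_A$ is $\frac d{ds}\langle\Omega_s,A\Omega_s\rangle$, which is at most $C_{\mathcal V,u}\|A\|$ because $\mathcal V\subset C_c^\infty$. If $\beta$ is small, these errors are less than $\ka$, so the constants can be taken independent of $N$ and $\vep$. Along \eqref{eq:cl}, with $E_A$ in the definition of $\cF$,
\[
\frac d{dt}\G_{\rm cl}=-\frac1N(\Xi-\uu)\cdot(\nabla\uu)(\Xi-\uu)+\frac1N\mathsf b\cdot(\Xi-\uu)+\cD\cF\le C(\G_{\rm cl}+C_*\delta).
\]
Gronwall's lemma, \eqref{eq:coer} and \eqref{eq:Cb} now give
\begin{equation}\label{eq:clconv}
\Big|\frac1N\sum_ib(x_i^t,\xi_i^t)-\int b(x,u^t)\,n^t\Big|^2\le C_b\big(\G_{\rm cl}(0,X^0,\Xi^0)+C_*\delta\big),
\end{equation}
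where $\xi_i^t$ are the components of $\Xi^t$.

\emph{Step 4: the adiabatic limit.} Near the trajectory, $U_A$ is smooth. The ground state projection $\Pi(X)$ is $C^2$ in operator norm there, since the distorted eigenvector is smooth with values in $H^2$. Define $\Omega^t$ by
\[
\dot\Omega^t=\big(\Xi^t\cdot\nabla\Pi(X^t)\big)\Omega^t .
\]
Then $\Omega^t$ is a normalized ground state at $X^t$, and $\Pi(X^t)\dot\Omega^t=0$.

Let $\varphi^t=\hbar^{-3N/4}a^t(\hbar^{-1/2}(X-X^t))e^{i(S^t+\Xi^t\cdot X)/\hbar}$ be the usual semiclassical wave packet issued from $\varphi_\hbar^0$. Its Schwartz profile $a^t$ solves the Schr\"odinger equation with the quadratic potential given by the Hessian of $NU_A$ at $X^t$. We cut $\varphi^t$ off to a small fixed ball around $X^t$. Taylor's formula gives, in $L^2$,
\[
\Big(i\hbar\p_t+\frac{\hbar^2}2\Delta_X-NU_A\Big)\varphi^t=O(\hbar^{3/2}),\qquad(-i\hbar\nabla_X-\Xi^t)\varphi^t=O(\hbar^{1/2}).
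\]

Put $L(X)=N(\He(X)+A-E_A(X))$. For $\psi\in C^1([0,T];H^2)$, consider
\[
\Phi_{\rm app}^t=\varphi^t(X)\big(\Pi(X)\Omega^t+\hbar\psi^t\big).
\]
Its residual in \eqref{eq:full} is
\[
\hbar\,\varphi^t(X)\Big[i\Pi(X)\dot\Omega^t+i\big(\Xi^t\cdot\nabla\Pi(X)\big)\Omega^t-L(X)\psi^t\Big]+O_\psi(\hbar^{3/2}).
\]
The map $X\mapsto L(X)$ is strongly continuous from $H^2$ to $L^2$. So, as $X\to X^t$, the bracket tends to $i\dot\Omega^t-L(X^t)\psi^t$, uniformly in $t$. Since $\dot\Omega^t\perp\ker L(X^t)$, this expression vanishes for some $\psi\in C([0,T];H^2)$. Approximating that function by $C^1$ functions makes the expression arbitrarily small. Duhamel's formula then yields
\[
\lim_{\hbar\to0}\ \sup_{t\le T}\|\Phi^t-\varphi^t\otimes\Omega^t\|=0 .
\]
Hence $\langle\Phi^t,b^{\rm Weyl}(x_i,\hbar D_{x_i})\Phi^t\rangle\to b(x_i^t,\xi_i^t)$, and \eqref{eq:clconv} proves the estimate in the theorem. Its last assertion follows from \eqref{eq:upper} and \eqref{eq:good}, on taking $|\xi_i^0-u^0(x_i^0)|\le\vep$.\qed

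\end{document}
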